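\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{construction}[subsection]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Ebar}{\overline{\mathrm{Emb}}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Sp}{\Sigma^{\infty}}
\newcommand{\Om}{\Omega^{\infty}}
\newcommand{\Spt}{\mathsf{Spt}}
\newcommand{\Fin}{\mathsf{Fin}_*}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\Ed}{\mathrm{Ed}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pt}{\mathrm{pt}}
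\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wG}{\widehat{\Gamma}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Orthogonal derivatives of embedding spaces]{Connected graphs and the orthogonal derivatives of spaces of embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all of the derivatives, in the sense of orthogonal calculus, of the space of embeddings modulo immersions of $M$ in $N\times V$, for any compact manifold $N$ and any compact neat submanifold $M$. The $n$-th derivative is a spectrum of sections over a moduli space of connected metric graphs of rank $n$ with legs on $M$. This supplies the unstable description announced by Arone in 2009. The proof shows that unstable derivatives are the derived primitives of stable ones, and computes these primitives by a levelling map from metric graphs to partition poset complexes.
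\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a compact smooth manifold and $M\subseteq N$ a compact neat submanifold. Either boundary may be empty. For an inner product space $V$, the space $\Ebar(M,N\times V)$ of \emph{embeddings modulo immersions} is the homotopy fibre, over the inclusion, of
\[ \Emb_\partial(M,N\times V)\longrightarrow \Imm_\partial(M,N\times V).\]
As a functor of $V$ it is one of the basic examples in Weiss's orthogonal calculus \cite{W-orth}. It has a Taylor tower whose $n$-th layer is $\Om\big((\partial_n\wedge S^{nV})_{hO(n)}\big)$, for a spectrum $\partial_n$ with $O(n)$-action called the $n$-th derivative.

The first derivative is the subject of the metastable theory of Haefliger and Dax \cite{Dax}, \cite{GKW}. Arone \cite{Arone} computed all derivatives of the \emph{suspension spectrum} of $\Ebar(M,N\times V)$, for $N$ stably parallelizable, in terms of spaces of forests. He announced a sequel which would describe the derivatives of the space itself by means of connected graphs. As far as we know that sequel has not appeared, and no such description has been proved for $n\geq 2$. In this paper we prove one for all $n$, $M$ and $N$.

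By a \emph{graph} we mean a finite one-dimensional CW complex $\Gamma$ whose vertices are either univalent (the \emph{legs}) or of valence at least three, and which has a leg in every component. Write $L$ for its set of legs and $\Ed(\Gamma)$ for its set of edges. Its \emph{rank} is that of $H_1(\Gamma,L)$. Given $x\colon L\to M$, let $\Th(\Gamma,x)$ be the Thom spectrum of the vector bundle
\[ \varphi\longmapsto H^1(\Gamma,L;\varphi^*TN)\]
over the space of maps $\varphi\colon\Gamma\to N$ extending $x$. Our main result is stated informally here, and precisely as Theorem \ref{thm:precise}.

\begin{theorem}\label{thm:main-1}
For $n\geq 1$, the $n$-th derivative of $V\mapsto \Ebar(M,N\times V)$ is a spectrum of sections over the moduli space of connected metric graphs $\Gamma$ of rank $n$ with a map $x\colon L\to M$. The sections vanish at infinity and wherever a leg lies on $\partial M$. The fibre at $(\Gamma,x)$ is the derivative of the homogeneous functor $V\mapsto \Th(\Gamma,x)\wedge S^{H^1(\Gamma,L;V)}$.
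\end{theorem}

Filtering by the number of edges turns this into a finite formula. Let $Z_\Gamma$ be the spectrum of sections of $x\mapsto\Th(\Gamma,x)$ over $M^L$, relative to the boundary of $M^L$.

\begin{corollary}\label{cor:layers}
The $n$-th layer of $V\mapsto\Ebar(M,N\times V)$ is the infinite loop space of a spectrum with a natural finite filtration, whose quotients are
\[ \bigvee_{\Gamma}\Big( Z_\Gamma\wedge S^{-\RR^{\Ed(\Gamma)}}\wedge S^{H^1(\Gamma,L;V)}\Big)_{h\Aut\Gamma}.\]
Here $\Gamma$ runs over the isomorphism classes of connected graphs of rank $n$ with a given number of edges.
\end{corollary}

The passage from stable to unstable derivatives is not special to embeddings, and we record it as a second theorem. Analytic functors and the derived primitives $\Prim$ are introduced in Definitions \ref{def:analytic} and \ref{def:prim}.

\begin{theorem}\label{thm:main-2}
Let $F$ be a functor from inner product spaces to based spaces. Suppose that $F(V)$ is simply connected for large $V$ and that $\Sp F$ is analytic. Then for $n\geq 1$ there is a natural $O(n)$-equivariant equivalence
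\[ \partial_nF\xrightarrow{\ \sim\ }\Prim\big(K\mapsto\partial_n\Sp F^K\big),\]
where $K$ ranges over finite based sets and $F^K=\Map_*(K,F)$.
\end{theorem}

\subsection{Outline of the argument}
We take two ideas from Clark's study \cite{Clark} of the Goodwillie derivatives of the identity. The first, which he builds on work of Arone-Kankaanrinta \cite{AK}, is to reach an unstable invariant through the cosimplicial resolution by $Q=\Om\Sp$, and to express the outcome as derived primitives. In orthogonal calculus this leads to Theorem \ref{thm:main-2}.

The second is to compare chains of partitions with weighted trees by \emph{levelling}, that is, by recording the partition seen at each height. When $M$ is a union of discs, the stable derivatives are built from partition poset complexes (Proposition \ref{prop:stable}), and their primitives are not visible in that model. We extend levelling from trees to all metric graphs, and show that it remains a stable equivalence (Theorem \ref{thm:levelling}). In the larger model the product is disjoint union, so the primitives are given by the connected graphs. An induction over handles then passes from discs to $M$.

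\subsection{Comparison with earlier work}
That the answer should involve connected graphs is Arone's prediction \cite{Arone}. For Euclidean targets, the rational homotopy of these spaces is described by hairy graph complexes, by work of Arone-Turchin \cite{AT} and Fresse-Turchin-Willwacher \cite{FTW} following \cite{ALV}. Those results rest on rational formality. Theorem \ref{thm:main-1} holds over the sphere spectrum, retains the $O(n)$-action, and puts no condition on the fundamental group or tangent bundle of $N$. For arcs in any manifold, Kosanovi\'c \cite{Kos} has described the layers of a different tower, that of embedding calculus, and identified their lowest homotopy groups with groups of decorated trees.

Several of our steps have known antecedents. The map in Theorem \ref{thm:main-2} is modelled on the comparison map of Behrens-Rezk \cite{BR} for the Bousfield-Kuhn functor (see also \cite{Heuts}), and Lemma \ref{lem:prim} is a form of Pirashvili's vanishing lemma \cite{Pir}. The inclusion-exclusion argument in Proposition \ref{prop:stable} follows \cite{ALV} and \cite{Arone}. The cancellation of cells in Theorem \ref{thm:levelling} is the one used to compute the cohomology of Kontsevich's graph operad \cite{Kon}, \cite{LV}. The role of connected graphs as its primitives appears over $\mathbb{Q}$ in \cite{SW}. Our moduli spaces are versions of the spaces of based graphs in \cite{HV}.

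\subsection{Applications}
The formula uses only the maps $\partial M\to M\to N$ and the vector bundle $TN$. All the derivatives therefore depend only on the homotopy type of these data. In particular they do not depend on the smooth structure of $M$, nor on how $M$ is knotted in $N$.

Taking $M=N=D^m$ gives long embeddings $\RR^m\to\RR^m\oplus V$ modulo immersions. The $n$-th layer is then assembled from finitely many Thom spectra over classifying spaces of finite groups, one for each connected graph of rank $n$. We spell this out in Appendix \ref{app:examples}.

\subsection{Conventions and notation}
We work in the $\infty$-categories of spaces and spectra, and limits and colimits are taken there unless they are called strict. Group actions on spectra are Borel actions, and $\Spt^{O(n)}$ denotes spectra with an action of $O(n)$. For a based space $K$ we write $Z^K$ for the cotensor.

If $G$ is a finite group, we call a spectrum with $G$-action \emph{finitely induced} when it is obtained by finitely many extensions from spectra of the form $G_+\wedge Z$. The norm map from homotopy orbits to homotopy fixed points is an equivalence for such a spectrum. The colimit of an equivariant local system of spectra over a compact manifold with free $G$-action is finitely induced, as one sees from a cell structure.

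\subsection{Organization of the paper}
Section \ref{sec:calculus} recalls orthogonal calculus and proves Theorem \ref{thm:main-2}. Section \ref{sec:graphs} defines the spectrum of sections. Section \ref{sec:levelling} compares graphs with partition poset complexes, and Section \ref{sec:proof} proves Theorem \ref{thm:main-1} and Corollary \ref{cor:layers}. Two geometric verifications are deferred to Appendix \ref{app:discs}, and Appendix \ref{app:examples} contains examples.

\section{Orthogonal calculus and derived primitives}\label{sec:calculus}

We consider continuous functors from finite-dimensional inner product spaces and linear isometric embeddings to based spaces or to spectra. Such a functor $F$ has Taylor approximations $T_nF$ and layers $D_nF$. We say that a functor, or a map of functors, has \emph{slope $k$} if there is a constant $c$ such that its value at $V$ is $(k\dim V-c)$-connected for all large $V$. The following facts are from \cite{W-orth} and its erratum, and from \cite{BO}.

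\begin{proposition}\label{prop:calculus}
Let $n\geq 1$.
\begin{enumerate}[label=(\arabic*)]
\item The construction $\Theta\mapsto(\Theta\wedge S^{nV})_{hO(n)}$ identifies $\Spt^{O(n)}$ with the $n$-homogeneous functors to spectra, and $\Om$ identifies these with the $n$-homogeneous functors to based spaces. We write $\partial_nF$ for the object corresponding to $D_nF$.
\item The functors $T_n$ and $\partial_n$ preserve finite limits. On functors to spectra they preserve colimits, and $\partial_n\Om E\simeq\partial_nE$.
\item A map of slope $k+1$ induces an equivalence on $T_k$, for every $k\geq 0$.
\end{enumerate}
\end{proposition}

We also use two connectivity estimates. If $X$ is a $k$-connected based space with $k\geq1$, then
\begin{equation}\label{eq:freudenthal}
X\longrightarrow\Tot_sQ^{\bullet+1}X\quad\text{is $((s+2)k+1)$-connected}
\end{equation}
by \cite{BH}. Next, the Goodwillie tower $\{P_r\}$ of $\Sp\Om$ has layers $E^{\wedge r}_{h\Sigma_r}$, and its first stage is the counit. If $E$ is $k$-connected with $k\geq1$, then $\Sp\Om E\to P_r(E)$ is $(r+1)k$-connected (see \cite{AhK}).

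\begin{definition}\label{def:analytic}
A functor $E$ to spectra is \emph{analytic} if $T_0E\simeq *$ and the map $E\to T_nE$ has slope $n+1$ for every $n\geq 0$.
\end{definition}

The $n$-th layer of an analytic functor has slope $n$. Conversely, an $n$-homogeneous functor of slope $n$ is analytic for $n\geq 1$.

\begin{lemma}\label{lem:analytic}
Analytic functors are closed under finite limits, extensions, homotopy orbits by finite groups, smash products, and $\Sp\Om$. If $E$ is analytic, then the $\Sigma_r$-spectrum $\partial_n(E^{\wedge r})$ is finitely induced.
\end{lemma}

\begin{proof}
The first three closure properties follow from Proposition \ref{prop:calculus}(2). By part (3), a functor is analytic if for every $n$ it admits a map of slope $n+1$ to an analytic functor. The map $E\wedge E'\to T_nE\wedge T_nE'$ has slope $n+1$. Its target is a finite extension of the functors
\[ D_iE\wedge D_jE'\simeq\big(\partial_iE\wedge\partial_jE'\wedge S^{(i+j)V}\big)_{h(O(i)\times O(j))},\]
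which are homogeneous of degree and slope $i+j$. This treats smash products. The maps $\Sp\Om E\to P_n(E)$ then treat $\Sp\Om$.

For the last claim we may replace $E$ by $T_nE$. The Taylor tower gives a finite $\Sigma_r$-equivariant filtration of $E^{\wedge r}$ with associated graded $(\bigvee_iD_iE)^{\wedge r}$, and only the part of total degree $n$ contributes to $\partial_n$. Regard $\partial_iE$ as a functor $U\mapsto\partial E(U)$ of an $i$-dimensional inner product space. By the displayed formula, $\partial_n(E^{\wedge r})$ is the colimit of $\partial E(U_1)\wedge\cdots\wedge\partial E(U_r)$ over the compact manifold of ordered orthogonal decompositions $\RR^n=U_1\oplus\cdots\oplus U_r$ with all $U_i\neq 0$. The group $\Sigma_r$ acts freely on this manifold.
\end{proof}

\subsection{Derived primitives}
Let $\Fin$ be the category of finite based sets, and let $C\colon\Fin^{\op}\to\Spt^{O(n)}$ be a functor with $C(*)\simeq *$. For a levelwise finite based simplicial set $Y$ put $C(Y)=\Tot C(Y_\bullet)$. The inclusions of wedge summands give maps $C(K\wedge Y)\to C(Y)^K$, natural in $K\in\Fin$, and hence a map $\Sigma C(S^1\wedge Y)\to C(Y)$.

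\begin{definition}\label{def:prim}
The \emph{derived primitives} of $C$ are $\Prim C=\lim_j\Sigma^jC(S^j)$.
\end{definition}

This is dual to the description of topological Quillen homology as a stabilization. The functor $\Prim$ preserves all limits.

\begin{lemma}\label{lem:prim}
Let $C(K)=Z^{K^{\wedge r}}$. Then $\Prim C\simeq Z$ if $r=1$, and $\Prim C\simeq *$ if $r\geq 2$.
\end{lemma}

\begin{proof}
We have $C(Y)\simeq Z^{|Y|^{\wedge r}}$, and the maps of the tower are induced by the diagonal $S^1\to(S^1)^{\wedge r}$. This is the identity for $r=1$ and is null for $r\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-2}]
Since $\partial_n$ preserves finite products, the unit $F^K\to Q(F^K)$ gives maps $(\partial_nF)^K\to\partial_n\Sp F^K$. Applying $\Prim$ and Lemma \ref{lem:prim} produces a map
\[ c_F\colon\partial_nF\longrightarrow\Prim\big(K\mapsto\partial_n\Sp F^K\big),\]
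natural in arbitrary functors $F$.

Suppose first that $F=\Om E$ with $E$ analytic. Then $F^K=\Om(E^K)$, and the counit gives a natural retraction $\partial_n\Sp F^K\to(\partial_nE)^K$ of the map above. It suffices to show that $\Prim$ annihilates the fibre of this retraction. By the Goodwillie tower of $\Sp\Om$ and Proposition \ref{prop:calculus}, that fibre is a finite extension of the functors
\[ K\longmapsto\Big(\partial_n(E^{\wedge r})^{K^{\wedge r}}\Big)_{h\Sigma_r}\qquad(2\leq r\leq n).\]
The $\Sigma_r$-spectra in parentheses are finitely induced by Lemma \ref{lem:analytic}, so the orbits may be replaced by fixed points. These commute with $\Prim$, and Lemma \ref{lem:prim} gives the vanishing.

Now let $F$ be as in the theorem. Each $\Sp Q^sF$ is analytic by Lemma \ref{lem:analytic}, so $c$ is an equivalence for every term of $Q^{\bullet+1}F$. It remains to see that the source and the target of $c$ both take $F\to Q^{\bullet+1}F$ to a limit diagram.

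The functor $F$ has slope $1$ by the Hurewicz theorem. By \eqref{eq:freudenthal} and Proposition \ref{prop:calculus}, the map $\partial_nF\to\Tot_s\partial_nQ^{\bullet+1}F$ is an equivalence for all $s\geq n$. This settles the source. For the target, recall that $\Sp F\to\Sp Q^{\bullet+1}F$ is a split cosimplicial object. For fixed $K$, the spectrum $\Sp(X^K)$ is naturally a wedge of smash powers of $\Sp X$. Hence $\partial_n\Sp F^K\to\partial_n\Sp(Q^{\bullet+1}F)^K$ is split as well, and so is a limit diagram for each $K$. Since $\Prim$ preserves limits, the proof is complete.
\end{proof}

\section{Graphs and their coefficient system}\label{sec:graphs}

From now on we fix $n\geq1$ and $M\subseteq N$, and put $d=\dim N$.

\subsection{Collapses}
For a graph $\Gamma$, let $\bar\Gamma$ be the connected complex obtained by identifying all legs to a single \emph{root}. We recover $\Gamma$ by cutting the root open. A set of edges which contains no cycle of $\bar\Gamma$ may be contracted in $\bar\Gamma$, and cutting the root open again gives a graph of the same rank. A \emph{collapse} $\Gamma\to\Gamma'$ is such a contraction followed by an isomorphism. Isomorphisms are taken combinatorially, as maps of half-edges.

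Graphs of rank $n$ and collapses form a category $\Gr_n$. It has finitely many isomorphism classes, since a count of half-edges shows that a graph of rank $n$ has at most $2n$ vertices. A connected one has at most $n+1$ legs.

A collapse induces a surjection $L(\Gamma')\to L(\Gamma)$, by following the unique contracted path back to the root. It also induces a surjection $\pi_0\Gamma'\to\pi_0\Gamma$. In particular, a collapse of a disconnected graph is disconnected.

\begin{lemma}\label{lem:faithful}
The group $\Aut\Gamma$ acts faithfully on $H_1(\Gamma,L)=H_1(\bar\Gamma)$.
\end{lemma}

\begin{proof}
Let $g$ act trivially, and let $\Gamma_0\subseteq\bar\Gamma$ be the largest connected subgraph which contains the root and is fixed pointwise. Suppose an oriented edge $e$ starts in $\Gamma_0$ and is not contained in it, so that $ge\neq e$. If $e$ lies on an embedded oriented cycle, then $g$ fixes that cycle as a chain. The cycle then contains the two oriented edges $e$ and $ge$ with the same initial vertex, which is impossible. Otherwise $e$ separates. The part of $\bar\Gamma$ beyond $e$ contains a cycle, by the condition on valences, and $g$ moves this cycle to the disjoint part beyond $ge$. This is also impossible, so $\Gamma_0=\bar\Gamma$.
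\end{proof}

\subsection{Edge lengths}
Let $w(\Gamma)$ be the quotient of $[0,1]^{\Ed(\Gamma)}$ by the subspace where some edge has length $1$, or where the edges of length $0$ contain a cycle of $\bar\Gamma$. Extension by zero makes $w$ a functor from $\Gr_n^{\op}$ to based spaces. Filter $w$ by the number of edges of positive length. The $e$-th quotient is
\begin{equation}\label{eq:cells}
\bigvee_{|\Ed(\Gamma)|=e}\Gr_n(-,\Gamma)_+\wedge_{\Aut\Gamma}S^{\RR^{\Ed(\Gamma)}},
\end{equation}
and $\Aut\Gamma$ acts freely on $\Gr_n(-,\Gamma)$. So for any functor $\Phi\colon\Gr_n^{\op}\to\Spt^{O(n)}$, the weighted limit $\Nat(w,\Phi)$ has a finite filtration whose quotients are sums of the spectra
\begin{equation}\label{eq:quotients}
\Big(S^{-\RR^{\Ed(\Gamma)}}\wedge\Phi(\Gamma)\Big)^{h\Aut\Gamma}.
\end{equation}

\subsection{The coefficient system}\label{sec:coefficients}
To make $\Th(\Gamma,x)$ functorial we pass to fundamental groupoids. Let $\Cal{F}$ be the category whose objects are the groupoids with finitely many objects which are free on $n$ arrows. Its morphisms are the functors carrying a free basis bijectively to a free basis. We do not distinguish a groupoid from its classifying space. A morphism $Y'\to Y$ of $\Cal{F}$ then exhibits $Y$ as the homotopy pushout of $Y'\leftarrow\ob Y'\to\ob Y$. Let $\Cal{F}_N$ be the $\infty$-category of pairs $(Y,x)$ with $Y\in\Cal{F}$ and $x\colon\ob Y\to N$ a map of spaces.

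The topological groupoid of $d$-dimensional orthogonal local systems on $Y$ has classifying space naturally equivalent to $\Map(Y,BO(d))$. Indeed, the comparison map lies over $BO(d)^{\ob Y}$, and on fibres it is the equivalence $O(d)^n\simeq(\Omega BO(d))^n$. The spaces $H^1(Y,\ob Y;\xi)$ form a vector bundle of dimension $nd$ as the local system $\xi$ varies, and by excision this bundle is compatible with the morphisms of $\Cal{F}$. We pull it back along $\varphi\mapsto\varphi^*TN$ to the homotopy fibre of
\[ \Map(Y,N)\longrightarrow N^{\ob Y}\]
over $x$, and let $\Th(Y,x)$ be the resulting Thom spectrum. Put
\[ \Cal{T}(Y,x)(V)=\Th(Y,x)\wedge S^{H^1(Y,\ob Y;V)},\qquad\Theta(Y,x)=\partial_n\Cal{T}(Y,x).\]
Each $\Cal{T}(Y,x)$ is $n$-homogeneous. The functor $\Theta\colon\Cal{F}_N^{\op}\to\Spt^{O(n)}$ takes every morphism to an equivalence, because of the pushout property. It is thus a local system on the classifying space $|\Cal{F}_N|$.

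A graph $\Gamma\in\Gr_n$ has a fundamental groupoid $\Pi(\Gamma)\in\Cal{F}$ with object set $L(\Gamma)$. A collapse $\Gamma\to\Gamma'$ induces a morphism $\Pi(\Gamma')\to\Pi(\Gamma)$, by lifting paths and extending them along the contracted edges to the legs. We obtain a map from $\hocolim_{\Gamma}M^{L(\Gamma)}$ to $|\Cal{F}_N|$, and we write $\Theta(\Gamma,x)$ for the pullback of $\Theta$.

\begin{definition}\label{def:sections}
Let $U\subseteq M$ be an open set containing $\partial M$. For connected $\Gamma\in\Gr_n$, let $\Phi_U(\Gamma)$ be the spectrum of sections of $\Theta(\Gamma,-)$ over $U^{L(\Gamma)}$, relative to the subspace where some leg lies on $\partial M$. For disconnected $\Gamma$ put $\Phi_U(\Gamma)=*$. Restriction along the diagonals $U^{L(\Gamma)}\to U^{L(\Gamma')}$ makes $\Phi_U$ a functor on $\Gr_n^{\op}$, and we define
\[ \Cal{S}_n(U)=\Nat(w,\Phi_U)\in\Spt^{O(n)}.\]
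\end{definition}

Thus ``at infinity'' in Theorem \ref{thm:main-1} means that an edge reaches length $1$, that a cycle of $\bar\Gamma$ shrinks to a point, or that the graph falls apart as an edge shrinks into a leg.

\begin{theorem}\label{thm:precise}
There is an equivalence $\partial_n\Ebar(M,N\times-)\simeq\Cal{S}_n(M)$ in $\Spt^{O(n)}$.
\end{theorem}

\section{The partition poset complex and the levelling map}\label{sec:levelling}

\subsection{Basic open sets}\label{sec:basic}
Choose a collar $\partial N\times[0,1]$ which meets $M$ in $\partial M\times[0,1]$, and write $N_\rho$ for the complement of $\partial N\times[0,\rho]$. Give the interior of $N$ a complete metric with cylindrical ends. Choose $\delta>0$ so that $(n+1)\delta$ is less than both its injectivity radius and its convexity radius.

A \emph{small disc} is the interior $D$ of a smooth closed disc $\bar D$ of codimension zero in the interior of $M$, of diameter less than $\delta$. A \emph{basic set} $B$ is the union of a collar $\partial M\times[0,\rho)$, with $0<\rho\leq 1$, and finitely many small discs whose closures are disjoint and lie in $N_\rho$. If $\partial M$ is empty we take $\rho=1$. Basic sets form a poset $\Cal{B}$ under inclusion. Let $S(B)$ be the set of discs of $B$. Collapsing the collar to the basepoint makes $B\mapsto S(B)_+$ a functor $\Cal{B}\to\Fin$.

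Put $\Cal{I}=\Cal{B}\times\Fin$. For $i=(B,K)$ define the set $R=R(i)$ by $R_+=S(B)_+\wedge K$. It is a disjoint union of copies of $S(B)$, which we call \emph{sheets}. Each $r\in R$ determines a small disc $D_r$.

\subsection{Markings}
Let $\Cal{R}$ be the category whose objects are groupoids $Y\in\Cal{F}$ with a small disc $D_a$ for each object $a$. A morphism is a morphism $f$ of $\Cal{F}$ with $D_a\subseteq D_{f(a)}$ for all $a$. The natural zig-zag $\ob Y\xleftarrow{\sim}\coprod_aD_a\to N$ defines a functor $\Cal{R}\to\Cal{F}_N$, along which we restrict $\Cal{T}$ and $\Theta$. For a presheaf $T$ of based spaces on $\Cal{R}$, put
\[ \DD T=\Nat(T,\Theta)\in\Spt^{O(n)}.\]
The functor $\DD$ takes colimits to limits, and it inverts objectwise homology equivalences. Writing $h(y)=\Cal{R}(-,y)_+$, we have $\DD h(y)\simeq\Theta(y)$. A morphism into $y$ will be called a \emph{marking} of $y$.

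\subsection{The partition poset complex}\label{sec:par}
We only consider partitions $\Lambda$ of $R$ in which every block lies in one sheet. They are ordered so that the discrete partition $\hat0$ is least. The \emph{rank} of $\Lambda$ is the rank of the group $H_\Lambda\subseteq\ZZ^R$ spanned by the differences $[r]-[s]$ with $r$ and $s$ in a common block.

The \emph{partition poset complex} $\Par(\Lambda)$ is the order complex of $[\hat0,\Lambda]$, modulo the chains which omit $\hat0$ or $\Lambda$. As in \cite{Clark} we use height coordinates. A monotone step function $\mu\colon[0,1]\to[\hat0,\Lambda]$ determines the point whose barycentric coordinates are the lengths of the intervals on which $\mu$ takes each value.

A forest $\phi$ with vertex set $R$ and components $\Lambda$ defines a map
\begin{equation}\label{eq:forest-class}
[0,1]^{\Ed(\phi)}/\partial\longrightarrow\Par(\Lambda),
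\end{equation}
for which $\mu(t)$ is generated by the edges of length at most $t$. Given a total order on $R$, call $\phi$ \emph{increasing} if each vertex has at most one later neighbour. The reduced homology of $\Par(\Lambda)$ is free abelian, with basis the classes \eqref{eq:forest-class} of the increasing forests with components $\Lambda$. This is Bj\"orner's basis \cite{Bj}; see also \cite{Wachs}.

A partition $\Lambda$ of rank $n$ determines an object $y(\Lambda)\in\Cal{R}$, namely the equivalence relation on the union of its non-singleton blocks, with the discs $D_r$. Put
\[ \PP(i)=\bigvee_{\operatorname{rank}\Lambda=n}\Par(\Lambda)\wedge h(y(\Lambda)).\]
Say that $\Lambda$ \emph{survives} a morphism $f$ of $\Cal{I}$ if no element of a non-singleton block goes to the basepoint, and the partition $f_*\Lambda$ generated by the images of the blocks has rank $n$. In that case $f$ induces an isomorphism $H_\Lambda\cong H_{f_*\Lambda}$, a morphism $y(\Lambda)\to y(f_*\Lambda)$, and a rank-preserving map $[\hat0,\Lambda]\to[\hat0,f_*\Lambda]$. Sending the other summands to the basepoint makes $\PP$ a functor on $\Cal{I}$.

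\subsection{Labelled graphs}
A \emph{labelling} of $\Gamma\in\Gr_n$ is a function $L(\Gamma)\to R$ which sends the legs of each component into one sheet. Gluing $\Gamma$ to $R$ along this function gives a complex $\wG$, which we identify with the labelled graph. Its vertices outside $R$ are called \emph{internal}. Let $y(\wG)\in\Cal{R}$ be the fundamental groupoid of $\wG$ on the non-isolated points of $R$. A collapse carries labellings to labellings. It changes $\wG$ by a homotopy equivalence relative to $R$, and so changes $y(\wG)$ by an isomorphism.

Define
\[ \LL_i(\Gamma)=\bigvee_{\text{labellings}}h(y(\wG)),\qquad\GG(i)=\int^{\Gamma\in\Gr_n}w(\Gamma)\wedge\LL_i(\Gamma),\]
where the coend is strict. A morphism of $\Cal{I}$ acts by relabelling, with the value being the basepoint if some label goes to the basepoint.

A marking induces an isomorphism onto $H_1(\wG,R)=H_1(\Gamma,L)$. By Lemma \ref{lem:faithful}, marked labelled graphs therefore have no nontrivial automorphisms. It follows from \eqref{eq:cells} that $\GG(i)$ is also the homotopy coend. Its value at an object of $\Cal{R}$ is a CW complex with one open cell $(0,1)^{\Ed(\Gamma)}$ for each isomorphism class of labelled graphs marked by that object.

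\begin{construction}[Levelling]
Define $\ell\colon\GG(i)\to\PP(i)$ as follows. If $\wG$ contains a cycle, send its cell to the basepoint. Otherwise $\wG$ is a forest, its components give a partition $\Lambda$ of rank $n$, and $y(\wG)=y(\Lambda)$. Given edge lengths, let $\mu(t)$ be the partition in which two points of $R$ are equivalent when they are joined by a path of edges each of length at most $t$. Send the point to $\mu\in\Par(\Lambda)$, with the same marking.
\end{construction}

\begin{theorem}\label{thm:levelling}
The map $\ell$ is well defined, natural in $i\in\Cal{I}$, and an objectwise homology equivalence.
\end{theorem}

\begin{proof}
Collapses do not affect whether $\wG$ is a forest, and contracting edges of length $0$ does not affect $\mu$. Suppose $\wG$ is a forest. All its leaves lie in $R$, so each edge separates two points of a block. Hence $\Lambda$ has barycentric coordinate zero if some edge has length $1$. A cycle of $\bar\Gamma$ comes from a path between two distinct points of $R$, so $\hat0$ has coordinate zero if such a cycle has length $0$. The coordinates of $\mu$ depend continuously on the lengths. Thus $\ell$ is well defined.

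Let $f$ be a morphism of $\Cal{I}$. If a label of $\wG$ goes to the basepoint, or if $\wG$ has a cycle, then $f\ell$ and $\ell f$ are both trivial on its cell. Otherwise the relabelled graph is a forest exactly when $\Lambda$ survives $f$, and its step function is then $f_*\mu$. This proves naturality.

Fix an object of $\Cal{R}$, and let $C_0$ be the reduced cellular chain complex of the value of $\GG(i)$ there. The differential is the signed sum of the contractions of those edges which are not loops of $\bar\Gamma$. Enumerate $R=\{r_1,\dots,r_k\}$. Let $C_j\subseteq C_0$ be spanned by the graphs from which $r_1,\dots,r_j$ can be deleted in turn, with their edges, where each is required at its turn to be either isolated or univalent with neighbour in $R$. The deleted edges are loops of $\bar\Gamma$, and contracting any other edge does not disturb the condition. So $C_j$ is a subcomplex.

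The generators of $C_{j-1}/C_j$ are of two kinds. After $r_1,\dots,r_{j-1}$ have been deleted, either
\begin{enumerate}[label=(\alph*)]
\item $r_j$ is univalent and its neighbour is internal, or
\item $r_j$ has valence at least two.
\end{enumerate}
Those of kind (b) span a subcomplex. The only part of the differential leading from (a) to (b) is the contraction of the remaining edge at $r_j$. This is a bijection between the two kinds of marked graphs, whose inverse moves the remaining half-edges at $r_j$ onto a new internal vertex. Hence $C_{j-1}/C_j$ is the cone of an isomorphism, and is acyclic.

It follows that $C_k\to C_0$ is a quasi-isomorphism. Every component of $\wG$ meets $R$, and the deletions preserve this property. So $C_k$ is spanned by the marked increasing forests of rank $n$ with vertex set $R$, and its differential is zero. On their cells $\ell$ is the map \eqref{eq:forest-class}. It therefore carries a basis of homology to a basis, by \S\ref{sec:par}.
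\end{proof}

We can now compute the primitives.

\begin{proposition}\label{prop:connected}
There is an equivalence $\Prim\big(K\mapsto\DD\GG(B,K)\big)\simeq\Cal{S}_n(B)$, natural in $B\in\Cal{B}$.
\end{proposition}

\begin{proof}
The cells with $\Gamma$ disconnected form a subfunctor $\GG'(B,K)\subseteq\GG(B,K)$. A connected graph is labelled in a single sheet, so the quotient is $K\wedge\GG^c(B)$, where
\[ \GG^c(B)=\int^{\Gamma}w(\Gamma)\wedge\LL^c_B(\Gamma).\]
Here $\LL_B^c(\Gamma)$ is $\LL_{(B,S^0)}(\Gamma)$ for connected $\Gamma$, and is trivial otherwise.

A labelling of $\Gamma$ consists of a function $\lambda\colon L(\Gamma)\to S(B)$ and a non-basepoint element of $K^{\wedge\pi_0\Gamma}$. Let $y_0(\Gamma,\lambda)\in\Cal{R}$ be the groupoid $\Pi(\Gamma)$ with the discs specified by $\lambda$. The gluing morphisms $y_0(\Gamma,\lambda)\to y(\wG)$ give a map
\[ K^{\wedge\pi_0\Gamma}\wedge\bigvee_\lambda h(y_0(\Gamma,\lambda))\longrightarrow\LL_{(B,K)}(\Gamma),\]
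which is natural in $K$ and equivariant for $\Aut\Gamma$. It is inverted by $\DD$, since $\Theta$ inverts all morphisms. By \eqref{eq:quotients}, the functor $\DD\GG'(B,-)$ is therefore a finite extension of homotopy fixed points of functors $K\mapsto Z^{K^{\wedge r}}$ with $r\geq2$. Lemma \ref{lem:prim} gives
\[ \Prim\DD\GG(B,-)\simeq\DD\GG^c(B)\simeq\Nat(w,\DD\LL^c_B).\]

It remains to identify $\DD\LL^c_B$ with $\Phi_B$. Let $\Gamma$ be connected. The part of $B^{L}$ where some leg lies in the collar deformation retracts into the part where some leg lies on $\partial M$. So it contributes nothing to $\Phi_B(\Gamma)$, and we may take sections relative to all of it. The rest of $B^L$ is the disjoint union, over all $\lambda$, of the contractible spaces $\prod_{l\in L}D_{\lambda(l)}$. For $x$ in the $\lambda$-th of these, gluing gives a morphism $(\Pi(\Gamma),x)\to y(\wG)$ of $\Cal{F}_N$. It identifies the sections over that component with $\Theta(y(\wG))$. These morphisms commute with collapses and with inclusions of basic sets. Hence $\Phi_B\simeq\DD\LL^c_B$, naturally in $\Gamma$ and $B$.
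\end{proof}

\section{The derivatives of the embedding functor}\label{sec:proof}

\subsection{A model on basic sets}
Let $i=(B,K)$, where the collar of $B$ has length $\rho$. Let $O=O(i)$ be the space of families $\gamma=(\gamma_r)_{r\in R}$, where $\gamma_r$ is a path in $\Emb(\bar D_r,N_\rho)$ from the inclusion to an embedding $g_r$ whose image has diameter less than $\delta$. The space $O\times V^R$ is a contravariant functor of $i$ by restriction. On an element of $R$ which goes to the basepoint, we use the constant path and the zero vector.

Let $\Cal{E}(i)$ be the set of two-element subsets of $R$ lying in one sheet, together with an extra element $\infty$. For $e=\{r,s\}$ define the closed set
\[ Z_e=\big\{(\gamma,v)\in O\times V^R:\ g_r(\bar D_r)\cap g_s(\bar D_s)\neq\varnothing\text{ and }v_r=v_s\big\},\]
and put $Z_\infty=\varnothing$. A morphism $f\colon i'\to i$ induces a map $\Cal{E}(i')\to\Cal{E}(i)$. It sends a pair to $\infty$ if the two members are identified or if one of them goes to the basepoint. The preimage of $Z_{e'}$ under restriction is contained in $Z_{f(e')}$. When $f(e')=\infty$, this holds because each $g_r$ is injective and avoids the collar.

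For $K=S^0$, write $X_B(V)$ for the complement of all the $Z_e$. It is based at the constant paths and $v=0$. For general $K$ the complement is $X_B(V)^K$. The embeddings $(g_r,v_r)$ and the regular homotopies $t\mapsto(\gamma_r(t),tv_r)$ define a based map $X_B(V)\to\Ebar(B,N\times V)$, natural in $B$ and $V$.

\begin{lemma}\label{lem:model}
The space $O$ is weakly contractible, and $X_B(V)\to\Ebar(B,N\times V)$ is a weak equivalence.
\end{lemma}

For a nonempty subset $G\subseteq\Cal{E}(i)$, put $Z_G=\bigcap_{e\in G}Z_e$. Let $A_G(V)$ be the suspension spectrum of the homotopy cofibre of
\[ (O\times V^R)\smallsetminus Z_G\longrightarrow O\times V^R.\]
Then $A$ is a functor on the following category $\Cal{C}$. The objects are the pairs $(i,G)$, and a morphism $(i,G)\to(i',G')$ is a morphism $f\colon i'\to i$ with $G\subseteq f(G')$.

If $\infty\in G$ then $A_G\simeq *$. Otherwise $G$ generates a partition $\Lambda(G)$, and $Z_G$ is the product of a closed set $Z_G^N\subseteq O$ with the kernel of $V^R\to\Hom(H_{\Lambda(G)},V)$. Hence
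\begin{equation}\label{eq:AG}
A_G(V)\simeq\Sp C_G\wedge S^{\Hom(H_{\Lambda(G)},V)},
\end{equation}
where $C_G$ is the homotopy cofibre of $O\smallsetminus Z^N_G\to O$. This functor is homogeneous, with degree and slope equal to the rank of $\Lambda(G)$. Let $\Cal{C}_n\subseteq\Cal{C}$ be the full subcategory where $\infty\notin G$ and $\Lambda(G)$ has rank $n$.

\begin{lemma}\label{lem:convex}
\begin{enumerate}[label=(\arabic*)]
\item If $f$ defines a morphism $(i,G)\to(i',G')$ in $\Cal{C}_n$, then $\Lambda(G')$ survives $f$ and $f_*\Lambda(G')=\Lambda(G)$.
\item A functor $\Cal{C}\to\Spt^{O(n)}$ which vanishes outside $\Cal{C}_n$ is determined by its restriction to $\Cal{C}_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G''\subseteq G'$ consist of the pairs not sent to $\infty$. The image of $H_{\Lambda(G'')}$ contains $H_{\Lambda(G)}$, which has rank $n$. So $\Lambda(G'')=\Lambda(G')$, and $f$ is injective on $H_{\Lambda(G')}$. The claim follows. In particular $\infty\notin f(G')$.

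(2) By (1) and a comparison of ranks, a morphism of $\Cal{C}_n$ can factor only through objects of $\Cal{C}_n$. Let $\Cal{C}'$ be the full subcategory of objects which receive a morphism from $\Cal{C}_n$. No object of $\Cal{C}'\smallsetminus\Cal{C}_n$ maps to $\Cal{C}_n$, so on $\Cal{C}'$ the functor is right Kan extended from $\Cal{C}_n$. No object of $\Cal{C}\smallsetminus\Cal{C}'$ receives a map from $\Cal{C}'$, so on $\Cal{C}$ it is left Kan extended from $\Cal{C}'$.
\end{proof}

\begin{proposition}\label{prop:thom}
On $\Cal{C}_n$ there is a natural equivalence $A_G\simeq\Cal{T}(y(\Lambda(G)))$ of functors of $V$.
\end{proposition}

Lemma \ref{lem:model} and Proposition \ref{prop:thom} are proved in Appendix \ref{app:discs}.

\begin{proposition}\label{prop:stable}
The functor $\Sp X_B$ is analytic, and there is an equivalence $\partial_n\Sp X_B^K\simeq\DD\PP(B,K)$, natural in $(B,K)\in\Cal{I}$.
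\end{proposition}

\begin{proof}
For a finite nonempty family of open subsets $U_e$ of a space, the natural map
\[ \Sp_+\bigcap_eU_e\longrightarrow\lim_{G\neq\varnothing}\Sp_+\bigcup_{e\in G}U_e\]
is an equivalence, by Mayer-Vietoris and induction on the number of sets. Apply this to the complements of the $Z_e$. Since $O\times V^R$ is weakly contractible, we obtain
\[ \Sp X_B^K\simeq\Sigma^{-1}\lim_{\varnothing\neq G\subseteq\Cal{E}(i)}A_G,\]
naturally in $i$ and $V$. The limit is finite, so \eqref{eq:AG} and Lemma \ref{lem:analytic} show that $\Sp X_B$ is analytic.

Put $h_G=h(y(\Lambda(G)))$ for $(i,G)\in\Cal{C}_n$, and $h_G=*$ otherwise. This is a functor on $\Cal{C}^{\op}$, because morphisms of $\Cal{C}_n$ factor only within $\Cal{C}_n$. The functors $\partial_nA_G$ and $\DD h_G$ vanish outside $\Cal{C}_n$, and they agree on it by Proposition \ref{prop:thom}. They are equivalent by Lemma \ref{lem:convex}(2), and therefore
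\[ \partial_n\Sp X_B^K\simeq\DD\big(\Sigma\hocolim_Gh_G\big).\]

Let $P_{\leq\Lambda}$ and $P_{<\Lambda}$ be the posets of nonempty $G$ without $\infty$ which satisfy $\Lambda(G)\leq\Lambda$ and $\Lambda(G)<\Lambda$ respectively. The Bousfield-Kan formula reads
\[ \hocolim_Gh_G=\bigvee_{\operatorname{rank}\Lambda=n}\big(|P_{\leq\Lambda}|/|P_{<\Lambda}|\big)\wedge h(y(\Lambda)).\]
The map $G\mapsto\Lambda(G)$ sends the two posets to $(\hat0,\Lambda]$ and $(\hat0,\Lambda)$. In both cases it has a right adjoint, which assigns to a partition the set of all pairs within its blocks. So it induces an equivalence onto $|(\hat0,\Lambda]|/|(\hat0,\Lambda)|$. The suspension of this quotient is $\Par(\Lambda)$, with the barycentric coordinate of $\hat0$ as suspension coordinate.

For $(i',G)\in\Cal{C}_n$ and $f\colon i'\to i$, the object $(i,f(G))$ lies in $\Cal{C}_n$ exactly when $\Lambda(G)$ survives $f$. The resulting equivalence $\Sigma\hocolim_Gh_G\to\PP(i)$ is thus natural in $i$.
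\end{proof}

\subsection{From discs to manifolds}
Consider presheaves on the poset of open sets $U\subseteq M$ which contain $\partial M$. Such a presheaf $\Psi$ has \emph{degree at most $k$} if, for all pairwise disjoint closed subsets $J_0,\dots,J_k$ of $U$ which miss $\partial M$, the map
\begin{equation}\label{eq:cube}
\Psi(U)\longrightarrow\lim_{\varnothing\neq I\subseteq\{0,\dots,k\}}\Psi\Big(U\smallsetminus\bigcup_{j\in I}J_j\Big)
\end{equation}
is an equivalence.

Let $m=\dim M$ and $d'=d+\dim V\geq m+3$. The convergence theorem of Goodwillie, Klein and Weiss \cite{GK}, \cite[Corollary 2.5 and \S5]{GW} says that $\Emb_\partial(U,N\times V)$ has a natural $(k(d'-m-2)+1-m)$-connected map to a presheaf of degree at most $k$. The presheaf of immersions has degree at most $1$ \cite{W-emb}.

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Put $\Psi(U)=\partial_n\Ebar(U,N\times-)$. For a basic set $B$, the space $X_B(V)$ is simply connected for large $V$, by \S\ref{sec:shrinking} and general position. So Theorem \ref{thm:main-2} applies to $X_B$. Together with Lemma \ref{lem:model}, Proposition \ref{prop:stable}, Theorem \ref{thm:levelling} and Proposition \ref{prop:connected}, it gives equivalences
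\[ \Psi(B)\simeq\Prim\DD\PP(B,-)\simeq\Prim\DD\GG(B,-)\simeq\Cal{S}_n(B),\]
natural in $B\in\Cal{B}$.

For any finite subset of $U$, the basic sets $B\subseteq U$ containing it form a cofiltered poset. Hence $\hocolim_{B\subseteq U}B^j\simeq U^j$ for every $j$, by \cite[Theorem A.3.1]{HA}. The spectrum $\Phi_U(\Gamma)$ is the total fibre of a cube of spectra of sections over the spaces $U^I\times(\partial M)^{L\smallsetminus I}$, for $I\subseteq L$. It follows that $\Cal{S}_n(U)\simeq\lim_{B\subseteq U}\Cal{S}_n(B)$. Restriction to basic sets therefore defines a map of presheaves
\[ \alpha\colon\Psi\longrightarrow\Cal{S}_n,\]
which is an equivalence on basic sets.

Both presheaves invert isotopy equivalences, and we claim that both have degree at most $n+1$. For $\Ebar$ the map \eqref{eq:cube} with $k=n+1$ has slope $n+1$, by the convergence theorem. Proposition \ref{prop:calculus} then gives the claim for $\Psi$. For $\Cal{S}_n$, recall that a connected graph of rank $n$ has at most $n+1$ legs. If $|I|\leq n+1$, the $n+2$ open sets $(U\smallsetminus J_j)^I$ cover $U^I$, and the claim follows from Mayer-Vietoris.

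We finish by Weiss's induction over handles \cite[proof of Theorem 5.1]{W-emb}. Let $U$ be the interior in $M$ of a compact submanifold obtained from a collar by attaching handles. We show that $\alpha_U$ is an equivalence by induction, first on the largest index $q$ of a handle and then on the number of handles of that index. If there are no handles of positive index, then $U$ contains a basic set whose inclusion is an isotopy equivalence. Otherwise, let $J_0,\dots,J_{n+1}$ be parallel cocores of a $q$-handle. Up to isotopy equivalence, removing $j\geq1$ of them replaces this handle by $j-1$ handles of index $q-1$. So $\alpha$ is an equivalence on every term of the limit in \eqref{eq:cube}, and hence on $U$. In particular it is an equivalence on $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:layers}]
Let $\Gamma$ be connected. Since $M^L$ and its boundary form a finite CW pair, $\Phi_M(\Gamma)$ is the derivative of $V\mapsto Z_\Gamma\wedge S^{H^1(\Gamma,L;V)}$. This derivative is $Z_\Gamma\wedge\mathrm{Fr}_+$, where $\mathrm{Fr}$ is the manifold of orthonormal frames of $H^1(\Gamma,L;\RR)$ for an invariant inner product. The group $\Aut\Gamma$ acts freely on $\mathrm{Fr}$ by Lemma \ref{lem:faithful}. So the fixed points in \eqref{eq:quotients} may be replaced by orbits. Orbits commute with $(-\wedge S^{nV})_{hO(n)}$, which gives the stated quotients.
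\end{proof}

\appendix

\section{Proofs of Lemma \ref{lem:model} and Proposition \ref{prop:thom}}\label{app:discs}

The maps in this appendix are defined using whole discs, which makes them natural. That they are equivalences is checked one object at a time, and for that purpose we may replace each disc by its centre.

\subsection{Shrinking}\label{sec:shrinking}
Fix $i\in\Cal{I}$, and parametrize each $\bar D_r$ by the unit disc, with centre $c_r$. Let $O^{\pt}\supseteq O$ be defined like $O$ but without the bound on diameters. It is a space of paths with a fixed initial point, and so is contractible. By isotopy extension, the map
\[ O^{\pt}\longrightarrow N_\rho^R,\qquad\gamma\longmapsto(g_r(c_r))_r\]
is a fibration.

For $0\leq s<1$, let $\sigma_s\colon O^{\pt}\to O^{\pt}$ precompose each $\gamma_r(t)$ with scaling by $1-st$. This deformation fixes the paths of the centres, and it shrinks the images of the $g_r$ monotonically towards the points $g_r(c_r)$. Suppose that it preserves two spaces $W\subseteq W^{\pt}$, and that it carries each compact subset of $W^{\pt}$ into $W$ for $s$ close to $1$. Then $W\to W^{\pt}$ is a weak equivalence. We refer to this argument as \emph{shrinking}.

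\begin{proof}[Proof of Lemma \ref{lem:model}]
By shrinking, $O\to O^{\pt}$ is a weak equivalence. So is the inclusion of $X_B(V)$ into the subspace of $O^{\pt}\times V^R$ where the points $(g_r(c_r),v_r)$ are distinct. Evaluation at the centres therefore identifies $X_B(V)$ with the homotopy fibre of the inclusion of the configuration space into $(N\times V)^R$.

The same evaluation identifies $\Ebar(B,N\times V)$ with this homotopy fibre. Indeed, embeddings of $B$ are equivalent to configurations with a tangent $m$-frame at each point, and immersions of $B$ are equivalent to arbitrary tuples with such frames.
\end{proof}

\subsection{A natural Pontryagin-Thom map}
Let $(i,G)\in\Cal{C}_n$, and write $\Lambda$ for the set of non-singleton blocks of $\Lambda(G)$. We have $H_{\Lambda(G)}=\bigoplus_{b\in\Lambda}H_b$. The groupoid $y(\Lambda(G))$ is equivalent to the set $\Lambda$. So the mapping space of \S\ref{sec:coefficients} is naturally equivalent to the space $\Cal{M}$ of points $p\in N^\Lambda$ together with, for each $r\in b\in\Lambda$, a homotopy from the inclusion of $D_r$ to the constant map at $p_b$. The vector bundle on $\Cal{M}$ is
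\[ \nu=\bigoplus_{b\in\Lambda}\Hom(H_b,T_{p_b}N).\]

\begin{proof}[Proof of Proposition \ref{prop:thom}]
The splitting \eqref{eq:AG} is natural on $\Cal{C}_n$, by Lemma \ref{lem:convex}(1). So it suffices to identify $C_G$ naturally with the Thom space of $\nu$ over $\Cal{M}$.

Let $\Cal{N}$ be the space of pairs $(\gamma,p)\in O\times(\operatorname{int}N)^\Lambda$ such that $g_r(\bar D_r)$ lies in the open ball of radius $(n+1)\delta$ about $p_b$ whenever $r\in b$. Following $\gamma_r$ by the geodesics to $p_b$ defines a map $\Cal{N}\to\Cal{M}$, along which we pull back $\nu$. Let $S^\nu$ be the fibrewise one-point compactification over $\Cal{N}$. Write $\log$ for the inverse of the exponential map at $p_b$, and let $Q_G\subseteq S^\nu$ be the closed set of those $\psi\in\nu$ with
\[ \psi([r]-[s])\in\log g_r(\bar D_r)-\log g_s(\bar D_s)\qquad\text{for all }\{r,s\}\in G.\]
The zero section meets $Q_G$ exactly over the preimage $Z\subseteq\Cal{N}$ of $Z_G^N$. We thus have maps of pairs
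\begin{equation}\label{eq:zigzag}
(O,\,O\smallsetminus Z^N_G)\xleftarrow{\ a\ }(\Cal{N},\,\Cal{N}\smallsetminus Z)\xrightarrow{\ 0\ }(S^\nu,\,S^\nu\smallsetminus Q_G)\xleftarrow{\ a'\ }(S^\nu,\,\infty),
\end{equation}
and the cofibre of the last pair maps to the Thom space over $\Cal{M}$.

All of these maps are natural on $\Cal{C}_n$. A morphism restricts $\gamma$, and assigns to each block the point $p_b$ of the block into which it maps. It identifies the bundles $\nu$ by Lemma \ref{lem:convex}(1). It can only make the discs smaller and the conditions more numerous, so it preserves the complements of $Z$ and of $Q_G$.

We first show that $a$ is an equivalence on cofibres. The space $\Cal{N}$ is open in a product, so $\Cal{N}\to O$ is a microfibration with open image. Its nonempty fibres are intersections of convex balls, and so are contractible. By \cite[Lemma 2.2]{W-cat} it is a Serre fibration over its image, and hence a weak equivalence over every subspace of that image. The image contains $Z_G^N$, because there the discs of a block have a connected union made of at most $n+1$ sets of diameter less than $\delta$. Excision gives the claim.

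For the other maps we pass to centres. Let $\Cal{N}^{\pt}$ be the pullback of $O^{\pt}\to N_\rho^R$ to the manifold
\[ \Omega=\big\{(x,p)\in N_\rho^R\times(\operatorname{int}N)^\Lambda:\ \operatorname{dist}(x_r,p_b)<(n+1)\delta\text{ for }r\in b\big\}.\]
Over $\Omega$ the bundle $\nu$ has the section $q$ given by $q([r]-[s])=\log x_r-\log x_s$. In the last three pairs of \eqref{eq:zigzag}, replace $\Cal{N}$ by $\Cal{N}^{\pt}$, replace $Z$ by the zero set $Z^{\pt}$ of $q$, and replace $Q_G$ by the image of $q$. Every space involved changes by a weak equivalence, by shrinking. Likewise replace $\Cal{M}$ by the equivalent space which records only the paths of the centres.

The complement of the section $q$ in $S^\nu$ deformation retracts onto the section at infinity, so $a'$ is an equivalence on cofibres. Hence \eqref{eq:zigzag} defines a natural map from $C_G$ to the Thom space over $\Cal{M}$. The section $q$ is transverse to zero on $\Omega$, and $\Cal{N}^{\pt}\to\Omega$ is a fibration. The tubular neighbourhood theorem therefore identifies our map, up to the automorphism $-1$ of $\nu$, with the map of Thom spaces induced by $Z^{\pt}\to\Cal{M}$.

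The zero set of $q$ in $\Omega$ is a bundle of products of balls over the diagonal in $N_\rho^R$ determined by $\Lambda$. So $Z^{\pt}$ is equivalent to the homotopy fibre of the inclusion of that diagonal. This homotopy fibre is $\Cal{M}$, and the map $Z^{\pt}\to\Cal{M}$ is a weak equivalence.
\end{proof}

\section{Two explicit cases}\label{app:examples}

\subsection*{Rank one}
There are two connected graphs of rank $1$. One is a single edge with two legs. The other is a loop joined to one leg by a stem. Each has automorphism group $\Sigma_2$, and contracting the stem takes the second to the first. The space $w$ is $S^1$ for the edge, and is the cone on this circle for the other graph.

So the first layer is the infinite loop space of the $\Sigma_2$-homotopy orbits of a spectrum of sections over $M\times M$, relative to the diagonal and the boundary. The fibre at $(x,y)$ is the desuspended Thom spectrum of $TN\oplus V$ over the space of paths in $N$ from $x$ to $y$. This is the double point obstruction spectrum of the metastable theory \cite{Dax}, \cite{GKW}.

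\subsection*{Long embeddings}
Let $M=N=D^m$. All the mapping spaces are contractible, and the graph $\Gamma$ contributes to Corollary \ref{cor:layers} the Thom spectrum over $B\Aut\Gamma$ of the virtual representation
\[ H^1(\Gamma,L;\RR^m\oplus V)-\RR^{\Ed(\Gamma)}-\RR^m\otimes\RR^{L}.\]
With $d'=m+\dim V$, its dimension is $nd'-|\Ed(\Gamma)|-m|L|$. This is the degree of $\Gamma$ in the hairy graph complex of \cite{AT}. Rationally the Thom spectrum is a sphere if $\Aut\Gamma$ preserves the orientation, and is trivial otherwise. Over the sphere spectrum, the graphs with orientation-reversing symmetries are present as well, as is the homology of each $\Aut\Gamma$.

\end{document}
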